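\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\bP}{\mathbb{P}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dep}{depth}

\begin{document}

\title[Reduction of Hurwitz covers]{The cut-and-join equation and the bad reduction of Hurwitz covers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We count Hurwitz covers of the projective line over a $p$-adic field according to how badly they reduce modulo $p$. For general branch points, the largest valuation of the different along the special fiber is an integer. The covers for which it is at most $k$ are enumerated by the cut-and-join equation with all parts divisible by $p^{k+1}$ deleted. This holds for every genus, degree and prime. We also recover the locus of largest different from the monodromy, and find the exact $p$-adic radius of convergence of a generic algebraic function.
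\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\label{sect:intro}

Our aim is to show that the \emph{cut-and-join equation} \cite{GJ,V} governs the arithmetic of Hurwitz covers as well as their number. A cover of degree $d$ may become inseparable modulo a prime $p\le d$. We attach to it a number measuring the inseparability, and count the covers with each value of that number.

Let $K$ be a complete algebraically closed extension of $\bQ_p$, with valuation $v$ normalized by $v(p)=1$. Fix a genus $g$ and partitions $\nu,\mu$ of $d$ such that
$$
r=2g-2+\ell(\nu)+\ell(\mu)>0 .
$$
By a \emph{Hurwitz cover} we mean a map $f:Y\to\bP^1$ from a smooth connected projective curve of genus $g$ over $K$, with profile $\nu$ over $0$, profile $\mu$ over $\infty$, and simple branching over given distinct points $b_1,\dots,b_r\in K^*$. Covers are counted with the weight $1/|\Aut f|$.

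A \emph{factorization} consists of a permutation $\sigma_0\in S_d$ of type $\nu$ and transpositions $\tau_1,\dots,\tau_r$, together generating a transitive group, such that the last of the \emph{partial products}
$$
\sigma_j=\tau_j\cdots\tau_1\sigma_0,\qquad 0\le j\le r,
$$
has type $\mu$. By Riemann's existence theorem, the number of covers is $1/d!$ times the number of factorizations.

We call the branch points \emph{general} if $|b_1|\le\cdots\le|b_r|$ and those ratios $b_i/b_{i+1}$ that are units have algebraically independent residues over $\bF_p$. There are two extreme cases. The points are \emph{separated} if all the inequalities are strict. They are \emph{generic} if they are units with algebraically independent residues.

For $t\in\bR$ let $\eta_t$ be the Gauss valuation $\sum a_jx^j\mapsto\min_j(v(a_j)+jt)$ of $K(x)$. Let $t\in v(K^*)$, and let $y$ be an extension of $\eta_t$ to $K(Y)$, with valuation $v_y$. Choose a unit $u\in K(Y)$ at $y$ whose residue is a separating variable of the residue field, and put
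\begin{equation}
\label{eq:delta}
\delta(y)=v_y\left(\frac{1}{f}\,\frac{df}{du}\right)\ge0 .
\end{equation}
This is the valuation of the different at $y$. It vanishes exactly when the reduction of $f$ at $y$ is separable. We define
\begin{equation}
\label{eq:depth}
\dep(f)=\max\big\{\delta(y)\;\big|\; y \text{ lies over } \eta_{v(b_i)} \text{ for some } i\big\}.
\end{equation}
For generic branch points, the maximum is taken over the components of the special fiber of the normalization in $Y$ of the standard model of $\bP^1$. The \emph{depth of a factorization} is the largest $k$ such that $p^k$ divides the length of a cycle of one of $\sigma_0,\dots,\sigma_r$.

\begin{thm}
\label{thm:main}
Suppose that the branch points are general. Then the depth of every Hurwitz cover is an integer, and for each $k\ge0$,
\begin{equation}
\label{eq:main}
\sum_{\dep(f)=k}\frac{1}{|\Aut f|}
=\frac{1}{d!}\;\#\{\text{factorizations of depth }k\}.
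\end{equation}
\end{thm}

\begin{rem}
We comment on the scope of the formula.
\begin{enumerate}
\item No relation between $p$ and $d$ is assumed. The prime $2$ is allowed, and the parts of $\nu$ and $\mu$ may be divisible by $p$.
\item Some condition on the branch points is necessary. Cubic covers of genus $0$ with four simple branch points come from $3$-isogenies of elliptic curves. For $p=3$ and supersingular reduction, their depth lies strictly between $0$ and $1$.
\item For odd $p$ and generic branch points, depth zero means good reduction to a tame cover \cite[Exp.~XIII]{SGA}. The cases $k\ge1$, which are our main concern, divide up the covers with bad reduction.
\end{enumerate}
\end{rem}

We recall the earlier work. Fulton \cite{F} proved that simple covers have good reduction when $p>d$ and the branch points stay distinct. Raynaud \cite{R} and Wewers \cite{W} analyzed bad reduction when $p$ divides the order of the monodromy group once, and Obus \cite{O} treated cyclic Sylow subgroups. For the group $S_d$ both hypotheses mean $d<2p$. Bouw and Osserman \cite{BO} used stable reduction to count certain covers of degree $p$ with four branch points. Lifting and moduli of covers of degree $p$ are studied in \cite{BT,H}. We know of no earlier count of covers with bad reduction that holds in every degree.

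One cannot simply read the answer off a tropical cover \cite{CJM}. A finite \'etale cover of a $p$-adic annulus is of Kummer type only after the annulus has been shrunk \cite{L}, and if $|b_j|$ is close to $|b_{j+1}|$, nothing of the annulus between them is left. Our main observation is that the cycles whose lengths are \emph{most} divisible by $p$ remain visible, however thin the annulus is. For separated points put
$$
I_0=\big(v(b_1),\infty\big),\qquad
I_j=\big(v(b_{j+1}),v(b_j)\big),\qquad
I_r=\big(-\infty,v(b_r)\big).
$$

\begin{thm}
\label{thm:profile}
Suppose that the branch points are separated. For $t\in I_j$, let $\lambda_j(f)$ be the possibly empty partition formed by the local degrees of $f$ at the points $y$ over $\eta_t$ with $\delta(y)=\dep(f)$. It does not depend on $t$.

The number of covers with a given sequence $(\lambda_0,\dots,\lambda_r)$ is $1/d!$ times the number of factorizations such that, for every $j$, the partition $\lambda_j$ consists of the cycle lengths of $\sigma_j$ divisible by $p^k$, where $k$ is the depth of the factorization.
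\end{thm}

The depth also controls the denominators of algebraic functions, a question that goes back to Eisenstein. Lower bounds for the $p$-adic radius of convergence are due to Dwork and Robba \cite{DR}. For generic covers we obtain the exact value, so that (\ref{eq:main}) gives its distribution.

\begin{thm}
\label{thm:radius}
Let $f$ have generic branch points and depth $k\ge1$. Then its reduction has inseparable degree exactly $p^k$ on some component with $\delta=k$. For every unit $\xi\in K$ outside finitely many residue classes, the largest open disc about $\xi$ on which all $d$ branches of $f^{-1}$ are analytic has radius
$$
|p|^{\,k+\frac{1}{p-1}} .
$$
\end{thm}

The proof runs as follows. We regard $\delta$ as the valuation of the form $df/f$ on the skeleton of $Y$. Where $\delta$ is largest, the reduced form has a pole in every direction of the skeleton. If the branch points are separated, it has at most one zero, and this forces one of the poles to be simple. The residue of $df/f$ on the corresponding annulus is an integer, whose valuation is then the depth. The depth is also a continuous function on the Berkovich analytification of the Hurwitz space. It therefore does not change when we pull the branch points apart, and in the limit it can be computed from admissible covers in characteristic zero.

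We owe the use of the different as a piecewise linear function to Cohen, Temkin and Trushin \cite{CTT}. The fact that a degenerating differential has poles at all nodes of its lowest level is familiar from \cite{BCGGM,TT}.

Two problems are left open. We describe only the deepest part of the stable reduction. Also, Eynard, Mulase and Safnuk \cite{EMS} derived the Bouchard--Mari\~no recursion \cite{BM} from the Laplace transform of the ordinary cut-and-join equation. For the truncated equation we find the analogue of the Lambert curve, but we do not obtain a topological recursion.

In Section~\ref{sect:different} we describe the different on the skeleton, and in Section~\ref{sect:max} we locate its maximum. Section~\ref{sect:family} deals with families. The three theorems are proved in Section~\ref{sect:proof}. In Section~\ref{sect:caj} we write down the truncated cut-and-join equation and carry out two calculations with it. The Appendix lists some values.

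\section{The different of a Hurwitz cover}
\label{sect:different}

In this section the branch points are arbitrary, and we express the slopes of $\delta$ in terms of
$$
\omega=\frac{df}{f}.
$$
Extension of scalars changes neither the set of covers nor the invariants above. So whenever we study a single cover, we assume that $v(K^*)=\bR$. We use the structure theory of Berkovich curves as presented in \cite{BPR}.

Mark the zeros and poles of $f$ on $Y$. Since $r>0$, the marked curve has a stable model. Let $\Sigma\subset Y^\an$ be its skeleton. It is a finite connected graph, with an infinite leg for each marked point. The complement of $\Sigma$ and the marked points is a disjoint union of open discs, each attached to one point of $\Sigma$.

The residue field at $y\in\Sigma$ is the function field of a smooth projective curve $C_y$, whose closed points correspond to the directions at $y$. Let $\gamma(y)$ be the genus of $C_y$, and $n(y)$ the number of directions that lie in $\Sigma$. By stability,
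\begin{equation}
\label{eq:stable}
n(y)\ge1,\qquad 2\gamma(y)-2+n(y)\ge0 .
\end{equation}
We recall the slope formula: for $\phi\in K(Y)^*$, the slope of the valuation of $\phi$ in the direction $P\in C_y$ is the order at $P$ of the rescaled reduction of $\phi$.

Formula (\ref{eq:delta}) defines $\delta(y)=v_y(\omega/du)$ for every $y\in\Sigma$. It is independent of $u$, because $d/du$ preserves the valuation ring and induces the derivative with respect to the residue of $u$. Dividing $\omega$ by a constant of valuation $\delta(y)$ and reducing, we get a nonzero meromorphic form $\omega_y$ on $C_y$, defined up to a scalar.

\begin{lem}
\label{lem:slopes}
Let $y\in\Sigma$ and $P\in C_y$.
\begin{enumerate}
\item The number $\delta(y)$ is the valuation at $y$ of $\omega$, regarded as a section of the logarithmic dualizing sheaf of the stable model.
\item Suppose that $P$ points along $\Sigma$. Let $N$ and $s_P$ be the slopes of $v(f)$ and $\delta$ in this direction. Then $s_P=1+\ord_P\omega_y$. If $s_P=0$, then $N\ne0$ and $\delta(y)=v(N)$.
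\item Suppose that $P$ points into a disc $D$ outside $\Sigma$. Then $v(f)$ is constant on $D$, and $\ord_P\omega_y$ is the number of ramification points in $D$.
\item All points over $\eta_t$ lie in $\Sigma$. A segment of $\Sigma$ on which $v(f)$ has slope $N\ne0$ is mapped into $\{\eta_t\}_{t\in\bR}$, with local degree $|N|$.
\end{enumerate}
\end{lem}

\begin{proof}
The sheaf in (1) is generated by $du$ at a smooth unmarked point and by $du/u$ at a node or a marked point, where $u$ is a local coordinate. This gives (1). In particular, $\delta$ is continuous and piecewise linear on $\Sigma$.

For (2), choose $u\in K(Y)$ reducing to a uniformizer at $P$. It is a coordinate on a thin annulus in the direction $P$. There $f=cu^N(1+\epsilon)$ with $c\in K^*$ and $|\epsilon|<1$. Since $\log(1+\epsilon)$ is analytic on the annulus,
\begin{equation}
\label{eq:Laurent}
\omega=\bigg(N+\sum_{j\ne0}a_ju^j\bigg)\frac{du}{u}.
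\end{equation}
Along the skeleton of the annulus, $\delta$ is the valuation of the series in parentheses. The slope formula gives $s_P=1+\ord_P\omega_y$. Near $y$ a single term of the series dominates, and its exponent is $s_P$. If $s_P=0$, this term is $N$.

On the disc in (3), $f$ has no zeros or poles, so $f=c(1+\epsilon)$ with $|\epsilon|<1$. The zeros of $\omega$ in $D$ are the ramification points, and they are simple. Their number is $\ord_P\omega_y$ by Weierstrass preparation.

The same expression for $f$ shows that $f(D)$ contains no $\eta_t$. On an annulus with $N\neq0$, the rescaled reduction of $f$ is the $N$-th power of a generator of the residue field. This proves (4).
\end{proof}

Near a marked point of order $N$, the expansion (\ref{eq:Laurent}) has only positive exponents $j$. Hence $\delta$ is eventually constant on each leg, and it attains a maximum on $\Sigma$.

\section{The maximum of the different}
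\label{sect:max}

In this section we determine where that maximum is attained when the branch points are separated.

\begin{prop}
\label{prop:max}
Suppose that the branch points are separated. Let $k$ be the maximum of $\delta$ on $\Sigma$, and $Z\subset\Sigma$ the set where it is attained.
\begin{enumerate}
\item The number $k$ is an integer, and $k=\dep(f)$.
\item The part of $Z$ on which $v(f)\in I_j$ is a disjoint union of open arcs, each contained in an edge or a leg of $\Sigma$. Each arc is mapped bijectively onto $\{\eta_t\}_{t\in I_j}$, with a constant local degree of valuation $k$. For at least one $j$ there is such an arc.
\end{enumerate}
\end{prop}

\begin{proof}
For $y\in\Sigma$, let $\rho(y)$ be the number of ramification points in the discs attached to $y$. By Lemma~\ref{lem:slopes}, the equality $\deg\omega_y=2\gamma(y)-2$ reads
\begin{equation}
\label{eq:balance}
\big(2\gamma(y)-2+n(y)\big)+\sum_P(-s_P)=\rho(y),
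\end{equation}
where $P$ runs over the directions in $\Sigma$. All branch points counted by $\rho(y)$ have valuation $v_y(f)$. Hence $\rho(y)\le1$, and $\rho(y)=0$ if $v_y(f)$ lies in one of the $I_j$.

Now let $y\in Z$. Every $s_P$ is a nonpositive integer. By (\ref{eq:stable}), both terms on the left of (\ref{eq:balance}) are nonnegative.

If $\rho(y)=0$, then $\gamma(y)=0$, $n(y)=2$, and both slopes vanish. If $\rho(y)=1$, then either all slopes vanish, or $\gamma(y)=0$, $n(y)=2$ and the slopes are $0$ and $-1$.

In every case some direction has $s_P=0$. Lemma~\ref{lem:slopes}(2) gives $k=v(N)$, where $N\ne0$ is the slope of $v(f)$ in that direction. Thus $k$ is an integer. Moving a little in that direction, we stay in $Z$ and reach a point where $v(f)$ lies in some $I_j$.

At any such point $\rho=0$. The point is therefore interior to an edge or a leg, and $Z$ contains a neighborhood of it in $\Sigma$. The two slopes of $v(f)$ there add up to zero, so $v(f)$ is linear on this neighborhood, with a slope of valuation $k$. Since $Z$ is closed and $f$ is proper, the arc continues until it covers all of $I_j$. Together with Lemma~\ref{lem:slopes}(4), this proves (2).

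Each $I_j$ has an endpoint $v(b_i)$. The closure of an arc thus contains a point of $Z$ over $\eta_{v(b_i)}$, and $\dep(f)=k$.
\end{proof}

In particular, $\lambda_j(f)$ is independent of $t\in I_j$, and the sequence $\lambda(f)=(\lambda_0(f),\dots,\lambda_r(f))$ determines the depth.

\section{Analysis of the different on the Hurwitz space}
\label{sect:family}

In this section we let the branch points move. We use three facts from \cite[\S3]{B}. Finite flat morphisms of analytic spaces are open and proper. Smooth morphisms are open. A finite separable extension of the completed residue field at a point of a good analytic space is induced by an \'etale neighborhood of that point.

Fix $\sigma_0$ of type $\nu$. A \emph{framing} of a cover is a numbering of the $d$ Puiseux branches of $f^{-1}$ at $0$ in which the local monodromy is $\sigma_0$. Framed covers have no automorphisms. They are parametrized by a scheme $\cH$ over $\overline{\bQ}$, which is finite and \'etale over the space of distinct points $(b_1,\dots,b_r)\in\mathbb{G}_m^r$. It carries a universal cover $\cY\to\cH\times\bP^1$.

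If $z_\nu$ is the order of the centralizer of $\sigma_0$, then a cover has $z_\nu/|\Aut f|$ framings up to isomorphism, and $\sigma_0$ has $d!/z_\nu$ conjugates. It therefore suffices to compare framed covers with factorizations that begin with $\sigma_0$.

We take Berkovich analytifications over $\bC_p$. A point $h\in\cH^\an$ gives a cover over its completed residue field. The invariants of $h$ are those of this cover, after extension of scalars.

\begin{lem}
\label{lem:continuous}
The depth is a continuous function on $\cH^\an$.
\end{lem}

\begin{proof}
Send $(h,t)$ to the point $\eta_t$ in the fiber over $h$. This defines a map $\cH^\an\times\bR\to(\cH\times\bP^1)^\an$, which is continuous by the formula for the Gauss valuation. Let $\Gamma$ be the pullback of the topological space $\cY^\an$. The projection
\begin{equation}
\label{eq:Gamma}
\Gamma\longrightarrow\cH^\an\times\bR
\end{equation}
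is open, proper and surjective, since the universal cover is finite and flat.

The universal stable curve with $\ell(\nu)+\ell(\mu)$ unordered markings is a proper Deligne--Mumford stack over $\mathbb{Z}_p$. Its logarithmic dualizing sheaf therefore has a model metric. This metric is continuous, as can be checked on a finite cover of the stack by a scheme. By Lemma~\ref{lem:slopes}(1) and (4), the function $\delta$ on $\Gamma$ is the valuation of $\omega$ in the pullback of this metric. Hence $\delta$ is continuous.

The fiberwise maximum of a continuous function along an open proper surjection is continuous. We evaluate this maximum at $t=v(b_i)$ and take the largest of the $r$ values.
\end{proof}

Let $\Omega\subset(\mathbb{G}_m^r)^\an$ be the open set $|b_1|<\cdots<|b_r|$, and $\cH_\Omega$ its preimage in $\cH^\an$. In the coordinates
$$
q_i=b_i/b_{i+1}\quad(1\le i<r)\qquad\text{and}\qquad b_r,
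$$
it is the product of $r-1$ punctured open discs and $\mathbb{G}_m^\an$. So $\Omega$ is connected.

\begin{prop}
\label{prop:constant}
The depth and the sequence $\lambda$ are locally constant on $\cH_\Omega$. The number of framed covers with a given $\lambda$ is the same for all separated branch points.
\end{prop}

\begin{proof}
The depth is continuous by Lemma~\ref{lem:continuous} and integral by Proposition~\ref{prop:max}. It thus has a constant value $k$ near a given $h_0\in\cH_\Omega$.

Fix $j$ and a number $t$ in the interval $I_j$ of $h_0$. Then $t\in I_j$ also for $h$ near $h_0$. After passing to an \'etale neighborhood, we may assume that the points $y_1,\dots,y_s$ of the geometric fiber over $(h_0,\eta_t)$ have distinct images in $\Gamma$. They have disjoint neighborhoods $W_a$, which can be taken arbitrarily small, with the following property. For $h$ near $h_0$, every point over $(h,\eta_t)$ lies in some $W_a$, and the local degrees of those in $W_a$ add up to the local degree $N_a$ at $y_a$.

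If $\delta(y_a)<k$, we may assume that $\delta<k$ on $W_a$.

If $\delta(y_a)=k$, then $y_a$ lies on one of the arcs of Proposition~\ref{prop:max}, along which the constant term of (\ref{eq:Laurent}) dominates. Hence there are a rational function $u$ and a constant $c$ such that
\begin{equation}
\label{eq:open}
\left|\frac{f}{c\,u^{N_a}}-1\right|<1,\qquad
\left|\frac{\omega}{N_a\,du/u}-1\right|<1
\end{equation}
at $y_a$. The inequalities are strict, so they survive a small change in $c$ and in the coefficients of $u$. We may therefore take $u$ and $c$ to be defined over an \'etale neighborhood of $h_0$, and assume that (\ref{eq:open}) holds on $W_a$.

Let $y\in W_a$ lie over $(h,\eta_t)$. The rescaled reduction of $f$ at $y$ is nonconstant. By the first inequality it is the $N_a$-th power of the rescaled reduction of $u$. The local degree at $y$ is thus at least $N_a$. It follows that $y$ is the only point of the geometric fiber in $W_a$, that its local degree is $N_a$, and that the reduction of $u$ generates the residue field. We can then use $u$ to compute $\delta(y)$, and the second inequality gives $\delta(y)=v(N_a)=k$. Hence $\lambda_j$ is constant near $h_0$.

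The locus in $\cH_\Omega$ with a given $\lambda$ is open and closed, and so it is finite and \'etale over $\Omega$. Its degree is constant because $\Omega$ is connected.
\end{proof}

\section{Proof of the counting formula}
\label{sect:proof}

In this section we first evaluate the constant of Proposition~\ref{prop:constant}, and then pass to the boundary of $\Omega$.

\begin{proof}[Proof of Theorem~\ref{thm:profile}]
We may choose the separated branch points as we like. Take $b_i=q^{r-i}$, and regard $q$ at first as a coordinate on the affine line over $\overline{\bQ}$. As $q\to0$, the marked target degenerates to a chain of $r$ lines. At its $j$-th node, for $0<j<r$, the total space has the coordinates
$$
x'=x/b_{j+1},\qquad x''=b_j/x,\qquad x'x''=q .
$$
After a finite base change, the framed covers form finitely many families over a punctured neighborhood of a point above $q=0$ on an algebraic curve. Each family extends across the point as a family of admissible covers \cite{HM}. At a node of the source above the $j$-th node of the target, the map has the \'etale local form
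\begin{equation}
\label{eq:node}
x'=u^N,\qquad x''=w^N .
\end{equation}
Now embed $\overline{\bQ}$ in $\bC$ and take $q$ small. Monodromy gives a bijection between the families and the factorizations beginning with $\sigma_0$. The monodromy of a circle between $|b_j|$ and $|b_{j+1}|$ is $\sigma_j$. So the exponents $N$ above the $j$-th node are the cycle lengths of $\sigma_j$.

Next embed $\overline{\bQ}$ in $\bC_p$. An \'etale morphism is a local analytic isomorphism at a $\bC_p$-point, so (\ref{eq:node}) holds on $p$-adic neighborhoods of the nodes. There is therefore an $\varepsilon>0$ such that, for all small $|q|$, the preimage of the annulus $|x'|,|x''|<\varepsilon$ is a disjoint union of annuli mapped by $u\mapsto u^N$. There is one annulus for each cycle of $\sigma_j$. On it we have $\omega=N\,du/u$, and so $\delta=v(N)$ along its skeleton. For $j=0$ and $j=r$, the same description holds over small punctured discs about $0$ and $\infty$.

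Thus each $I_j$ contains a $t$ for which the points over $\eta_t$ correspond to the cycles of $\sigma_j$, a cycle of length $N$ giving a point of local degree $N$ with $\delta=v(N)$. By Proposition~\ref{prop:max}, the maximum of $\delta$ is attained at one of these points, and they determine $\lambda(f)$. Hence the cover and its factorization have the same depth $k$, and $\lambda_j(f)$ consists of the cycle lengths of $\sigma_j$ divisible by $p^k$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For separated points the assertion follows from Proposition~\ref{prop:max} and Theorem~\ref{thm:profile}.

Let $\beta\in(\mathbb{G}_m^r)^\an$ be the point defined by general branch points, and put $S=\{i:|q_i|=1\}$. The projection to the coordinates $q_i$, $i\in S$, is open. By hypothesis it sends $\beta$ to the Gauss point with all radii equal to $1$. Every neighborhood of that point contains Gauss points with all radii less than $1$. The conditions $|q_i|<1$ for $i\notin S$ are open, so $\beta$ lies in the closure of $\Omega$.

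Since $\cH^\an$ is finite and \'etale over its base, each $h_0$ over $\beta$ lies in the closure of $\cH_\Omega$. Its depth is an integer by Lemma~\ref{lem:continuous}. Choose a neighborhood $U$ of $\beta$ whose preimage is a disjoint union of neighborhoods of the points $h_0$, on each of which the depth differs from $\dep(h_0)$ by less than $1/2$. Over $U\cap\Omega$ the depth is then equal to $\dep(h_0)$. For $U$ small, each of these neighborhoods has constant degree over $U$. So the number of framed covers of depth $k$ is the same at $\beta$ as at a point of $U\cap\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:radius}]
Let $h_0\in\cH^\an$ be the point of $f$. We first find a point $y_0$ over $\eta_0$ with $\delta(y_0)=k$ at which the reduction of $f$ is not a $p^{k+1}$-th power.

Let $h$ tend to $h_0$ along a net in $\cH_\Omega$. We may assume that each $h$ has depth $k$. Choose a point $y(h)$ on one of the arcs of Proposition~\ref{prop:max}, lying over $\eta_{t(h)}$. Since $v(b_i)\to0$ for all $i$, we can arrange that $t(h)\to0$. The map (\ref{eq:Gamma}) is proper, so the $y(h)$ have a limit point $y_0$ over $(h_0,\eta_0)$, and $\delta(y_0)=k$.

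Suppose that $|f/u^{p^{k+1}}-1|<1$ at $y_0$ for some $u$. As in the proof of Proposition~\ref{prop:constant}, this inequality extends to a neighborhood after an \'etale base change. Then $p^{k+1}$ divides the local degree at some $y(h)$. But that degree has valuation $k$. So $y_0$ has the required property.

Now discard finitely many residue classes. The preimage of the residue disc of $\xi$ is a union of open discs, each attached to a point $y$ over $\eta_0$. On such a disc choose a coordinate $u$ centered at any given preimage of $\xi$, and write
$$
f=\xi+\sum_{j\ge1}a_ju^j,\qquad v(a_j)\ge0 .
$$
The derivative has no zeros in the disc, so
\begin{equation}
\label{eq:coeff}
v(ja_j)\ge v(a_1)=\delta(y)\qquad\text{for all }j .
\end{equation}
Since $v(j)\le(j-1)/(p-1)$, the linear term dominates for $|u|<|p|^{1/(p-1)}$. The branch of $f^{-1}$ through $u=0$ is therefore analytic on the open disc of radius $|p|^{\delta(y)+1/(p-1)}$. As $\delta(y)\le k$, this gives the lower bound for the radius.

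Take $y=y_0$, and let $p^e$ be the inseparable degree of the reduction there. We know that $e\le k$. Outside finitely many residue classes $a_{p^e}$ is a unit, so (\ref{eq:coeff}) gives $e\ge k$. Thus $e=k$.

The reduction of $df/p^k$ now has a nonzero term $u^{p^k-1}du$, so its image under the Cartier operator is not zero. Away from the finitely many zeros of that image, the coefficient of $u^{p-1}du$ is nonzero too. This means that $v(pa_p)=k$. On the closed disc $|u|\le|p|^{1/(p-1)}$ the terms $a_1u$ and $a_pu^p$ then have the same norm. So $f$ maps this disc onto the closed disc of radius $|p|^{k+1/(p-1)}$ with degree greater than $1$, and the cover does not split over any larger open disc.
\end{proof}

\section{The truncated cut-and-join equation and its Laplace transform}
\label{sect:caj}

In this section we take $\nu=(1^d)$ and turn Theorem~\ref{thm:main} into a recursion. Put $m=p^{k+1}$. Let $h_{g,\mu}^{[m]}$ be the number of covers of depth at most $k$ with general branch points. In the normalization of \cite{EMS}, set
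$$
H_g(\mu)=\frac{|\Aut(\mu)|}{r!}\;h^{[m]}_{g,\mu},\qquad H_0(1)=1 .
$$

\begin{cor}
\label{cor:caj}
If a part of $\mu$ is divisible by $m$, then $H_g(\mu)=0$. Otherwise
\begin{multline}
\label{eq:caj}
r\,H_g(\mu)=\sum_{i<j}(\mu_i+\mu_j)\,H_g\big(\mu_{L\setminus\{i,j\}},\mu_i+\mu_j\big)\\
+\frac12\sum_{i\in L}\sum_{\alpha+\beta=\mu_i}\alpha\beta
\Bigg(H_{g-1}\big(\mu_{L\setminus\{i\}},\alpha,\beta\big)
+\sum_{\substack{g_1+g_2=g\\ I\sqcup J=L\setminus\{i\}}}
H_{g_1}(\mu_I,\alpha)\,H_{g_2}(\mu_J,\beta)\Bigg),
\end{multline}
where $L=\{1,\dots,\ell(\mu)\}$.
\end{cor}

\begin{proof}
By Theorem~\ref{thm:main} we are counting factorizations in which no partial product has a cycle of length divisible by $m$. The usual cut-and-join equation comes from deleting $\tau_r$. This leaves one transitive factorization, or two interleaved ones. If $\sigma_r$ satisfies our condition, then the original factorization satisfies it exactly when each remaining one does, whatever the interleaving. So the usual argument applies.
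\end{proof}

In the smallest degree in which a given depth occurs, the count has a closed form.

\begin{prop}
\label{prop:closed}
Let $d=p^k$ with $k\ge1$, and let $\mu=\nu=(1^d)$. If $N_g$ is the number of covers of genus $g$ and depth exactly $k$, then
\begin{equation}
\label{eq:closed}
\sum_{g\ge0}\frac{N_g}{z^{2g+2d-1}}=\frac{d^{\,2d-4}}{P(z)P'(z)},
\qquad
P(z)=\prod_{j=0}^{d-1}\left(z-\binom d2+dj\right).
\end{equation}
In particular $N_0=d^{\,2d-5}$.
\end{prop}

\begin{proof}
Consider walks on $S_d$ whose steps are transpositions, and give a walk of length $r$ the weight $z^{-r-1}$. By Theorem~\ref{thm:main}, $d!$ times the left side of (\ref{eq:closed}) counts the closed walks from the identity that meet the class $C$ of $d$-cycles.

Only the hook characters are nonzero on $C$. Their values there are $(-1)^j$, their degrees are $\binom{d-1}{j}$, and the sum of the transpositions acts on them by the roots of $P$. By the Frobenius formula, the walks from the identity to a given $d$-cycle, and those from a given $d$-cycle to $C$, have the generating functions
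$$
G=\frac{d^{\,d-2}}{P},\qquad E=\frac{P'}{d\,P}.
$$
Cut a walk from the identity at its first visit to $C$. This shows that the closed walks meeting $C$ and the walks ending in $C$ have generating functions in the ratio $G:E$. The latter function is $(d-1)!\,G$. So the former is $(d-1)!\,G^2/E$.
\end{proof}

Finally we consider the Laplace transform of the one-part numbers of genus zero, written as the power series
$$
y(x)=\sum_{n\ge1}nH_0(n)\,x^n .
$$
Without truncation it satisfies the equation $x=ye^{-y}$ of the Lambert curve. Truncation can only lower the coefficients, so the series converges for $|x|<1/e$. Put
$$
\zeta=e^{2\pi i/m},\qquad y_j=y(\zeta^jx),\qquad F(w)=\prod_{j=0}^{m-1}(w-y_j).
$$
The Lambert equation is replaced by the condition that a Schwarz--Christoffel integral send the roots of $F$ to the vertices of a fixed regular polygon.

\begin{prop}
\label{prop:Lambert}
We have $\sum_jy_j=0$. For small $x\ne0$,
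\begin{equation}
\label{eq:Lambert}
\int_{y_0}^{y_j}\frac{(1-w)\,dw}{\big(-F(w)\big)^{1/m}}
=\frac{\pi\,(\zeta^j-1)}{m\sin(\pi/m)} .
\end{equation}
Here the path is the broken line through $0$, and the root is the branch asymptotic to $x$ at $w=0$.
\end{prop}

\begin{proof}
No exponent in $y(x)$ is divisible by $m$, so $\sum_j y_j=0$. Put $D=x\,\partial/\partial x$ and $A=\frac1m\sum_jy_jDy_j$. The series $A$ is the part of $yDy$ with exponents divisible by $m$. Hence the Laplace transform of (\ref{eq:caj}) for $g=0$ and $\ell(\mu)=1$ is
$$
(1-y_j)\,Dy_j=y_j-A .
$$
We combine these equations into one, as is done for reductions of the Benney system \cite{Z}. Dividing by $w-y_j$ and summing over $j$, we find
$$
(1-w)\,DF+(w-A)\,\partial_wF=mF .
$$
For $\phi=(-F)^{-1/m}$ this reads
$$
D\big((1-w)\phi\big)+\partial_w\big((w-A)\phi\big)=0 .
$$
For $j\ne0$, the integral in (\ref{eq:Lambert}) is a constant multiple of the integral over a figure-eight loop around $y_0$ and $y_j$, along which $\phi$ is single-valued. It is therefore independent of $x$. Substituting $w=xs$ and letting $x\to0$, we obtain
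$$
(\zeta^j-1)\int_0^1(1-s^m)^{-1/m}ds ,
$$
and Euler's beta integral gives (\ref{eq:Lambert}).
\end{proof}

\appendix
\section*{Appendix. Examples of Hurwitz numbers of given depth}

The table splits the Hurwitz numbers with $\mu=\nu=(1^d)$ according to depth. The entries of largest depth come from (\ref{eq:closed}), and the others by subtraction. The totals in positive genus are taken from \cite{EMS}.

\begin{table}[htb]
\centering
\begin{tabular}{|c|c||r|r|r|}
\hline
$(p,d)$ & depth & $g=0$ & $g=1$ & $g=2$\\
\hline\hline
$(3,3)$ & $0$ & $1$ & $4$ & $13$\\
 & $1$ & $3$ & $36$ & $351$\\
 & total & $4$ & $40$ & $364$\\
\hline
$(2,4)$ & $1$ & $56$ & $1620$ & $36\,656$\\
 & $2$ & $64$ & $3840$ & $169\,984$\\
 & total & $120$ & $5460$ & $206\,640$\\
\hline
$(5,5)$ & $0$ & $5275$ & $564\,440$ & $45\,341\,875$\\
 & $1$ & $3125$ & $625\,000$ & $86\,328\,125$\\
 & total & $8400$ & $1\,189\,440$ & $131\,670\,000$\\
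\hline
\end{tabular}
\bigskip
\caption{Simple Hurwitz numbers of given depth.}
\end{table}

The first row can be checked independently. Simple cubic covers of genus $g$ correspond to \'etale cyclic triple covers of a hyperelliptic curve of genus $g+1$. An ordinary curve of that genus in characteristic $3$ has $(3^{g+1}-1)/2$ such covers.

\begin{thebibliography}{99}

\bibitem{BCGGM} M.~Bainbridge, D.~Chen, Q.~Gendron, S.~Grushevsky and M.~M\"oller, \emph{Compactification of strata of abelian differentials}, Duke Math. J. \textbf{167} (2018).

\bibitem{BPR} M.~Baker, S.~Payne and J.~Rabinoff, \emph{On the structure of non-archimedean analytic curves}, Contemp. Math. \textbf{605} (2013).

\bibitem{B} V.~Berkovich, \emph{\'Etale cohomology for non-Archimedean analytic spaces}, Publ. Math. IH\'ES \textbf{78} (1993).

\bibitem{BM} V.~Bouchard and M.~Mari\~no, \emph{Hurwitz numbers, matrix models and enumerative geometry}, Proc. Sympos. Pure Math. \textbf{78} (2008).

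\bibitem{BO} I.~Bouw and B.~Osserman, \emph{Some 4-point Hurwitz numbers in positive characteristic}, arXiv:0906.1793.

\bibitem{BT} U.~Brezner and M.~Temkin, \emph{Lifting problem for minimally wild covers of Berkovich curves}, J. Algebraic Geom. \textbf{29} (2020).

\bibitem{CJM} R.~Cavalieri, P.~Johnson and H.~Markwig, \emph{Tropical Hurwitz numbers}, J. Algebraic Combin. \textbf{32} (2010).

\bibitem{CTT} A.~Cohen, M.~Temkin and D.~Trushin, \emph{Morphisms of Berkovich curves and the different function}, Adv. Math. \textbf{303} (2016).

\bibitem{DR} B.~Dwork and P.~Robba, \emph{On natural radii of $p$-adic convergence}, Trans. Amer. Math. Soc. \textbf{256} (1979).

\bibitem{EMS} B.~Eynard, M.~Mulase and B.~Safnuk, \emph{The Laplace transform of the cut-and-join equation and the Bouchard--Mari\~no conjecture on Hurwitz numbers}, arXiv:0907.5224.

\bibitem{F} W.~Fulton, \emph{Hurwitz schemes and irreducibility of moduli of algebraic curves}, Ann. of Math. \textbf{90} (1969).

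\bibitem{GJ} I.~P.~Goulden and D.~M.~Jackson, \emph{Transitive factorisations into transpositions and holomorphic mappings on the sphere}, Proc. Amer. Math. Soc. \textbf{125} (1997).

\bibitem{SGA} A.~Grothendieck, \emph{Rev\^etements \'etales et groupe fondamental (SGA~1)}, Lecture Notes in Math. \textbf{224}, Springer, 1971.

\bibitem{HM} J.~Harris and D.~Mumford, \emph{On the Kodaira dimension of the moduli space of curves}, Invent. Math. \textbf{67} (1982).

\bibitem{H} M.~Hippold, \emph{Logarithmic Hurwitz spaces in mixed and positive characteristic with wild ramification}, arXiv:2602.16434.

\bibitem{L} W.~L\"utkebohmert, \emph{Riemann's existence problem for a $p$-adic field}, Invent. Math. \textbf{111} (1993).

\bibitem{O} A.~Obus, \emph{Vanishing cycles and wild monodromy}, arXiv:0910.0676.

\bibitem{R} M.~Raynaud, \emph{Sp\'ecialisation des rev\^etements en caract\'eristique $p>0$}, Ann. Sci. \'Ecole Norm. Sup. \textbf{32} (1999).

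\bibitem{TT} M.~Temkin and I.~Tyomkin, \emph{Reduction and lifting problem for differential forms on Berkovich curves}, Adv. Math. \textbf{397} (2022).

\bibitem{V} R.~Vakil, \emph{Genus 0 and 1 Hurwitz numbers: recursions, formulas, and graph-theoretic interpretations}, Trans. Amer. Math. Soc. \textbf{353} (2001).

\bibitem{W} S.~Wewers, \emph{Three point covers with bad reduction}, J. Amer. Math. Soc. \textbf{16} (2003).

\bibitem{Z} V.~E.~Zakharov, \emph{Benney equations and quasiclassical approximation in the method of the inverse problem}, Funct. Anal. Appl. \textbf{14} (1980).

\end{thebibliography}

\end{document}
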